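\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{OProb}{Open Problem}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\vr}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\lm}{\lambda}
\newcommand{\sa}{\sigma}
\newcommand{\pa}{\partial}
\newcommand{\inp}[2]{\langle#1,#2\rangle}

\begin{document}

\title{On free vibrations of a membrane of arbitrary shape and a Lyapunov center theorem for wave equations on surfaces}
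\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a compact Riemannian surface or a bounded open subset of the plane, and consider on $X$ the equation
\[
u_{tt}-\Delta u+mu\pm u^3=0 .
\]
We show that a simple linear mode which satisfies finitely many explicit non-resonance conditions continues to a family of time-periodic solutions. Their frequencies fill a set of one-sided density one at the linear frequency. No symmetry, integrability or Diophantine condition is assumed, and in the planar case the boundary is arbitrary. In particular, every bounded planar domain carries such solutions for all masses $m\geq0$ outside a discrete set. The result also covers analytic nonlinearities with a cubic leading term, axisymmetric domains in $\R^3$, and the plate equation on closed manifolds of dimension at most four.

\medskip
\noindent\textbf{Keywords.} Nonlinear wave equation; periodic solutions; small divisors; strongly indefinite functional.

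\noindent\textbf{MSC (2020).} 35B10, 35L71, 37K55, 58J45.
\end{abstract}

\section{Introduction}

A basic question about a conservative system is whether its linear oscillations survive when nonlinear terms are added. For finitely many degrees of freedom the answer is given by Lyapunov's center theorem. A simple linear frequency $\omega_*$ gives rise to a family of periodic orbits, provided that no other frequency is an integer multiple of $\omega_*$.

For a vibrating body one is led to an equation of the form
\begin{equation}\label{wave}
u_{tt}+Pu+f(x,u)=0,\qquad t\in\R,\quad x\in X,
\end{equation}
where $P$ is an operator with discrete spectrum $\lm_1\leq\lm_2\leq\cdots$, typically $P=-\Delta+m$. On functions of period $2\pi/\omega$ the linear part of \eqref{wave} has the eigenvalues
\begin{equation}\label{divisors}
\lm_j-\omega^2k^2,\qquad j\geq1,\quad k\geq0 .
\end{equation}
In general these numbers accumulate at zero, and the implicit function theorem does not apply.

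In one space dimension the subject is well developed. Rabinowitz \cite{Rab} found free vibrations of a string by variational methods when the period is a rational multiple of the length; see also \cite{BCN,Brezis}. The small divisors \eqref{divisors} were overcome by Kuksin \cite{Kuksin}, Wayne \cite{Wayne}, and Craig and Wayne \cite{CW}. The completely resonant Dirichlet problem was treated in \cite{GMP,BB06}.

In higher dimensions, Bourgain \cite{Bou95} constructed periodic solutions on the standard torus; see also \cite{BB10,GP}. Forced equations were later solved on Zoll manifolds \cite{BBP}, on compact Lie groups and homogeneous spaces \cite{BP}, and on flat tori \cite{BM}. Recent work on resonant equations concerns the sphere $S^3$ \cite{BLS,Sil,FM}. In all these cases the spectrum is known explicitly or lies in explicit narrow clusters. The Nash--Moser proofs use this to show that the pairs $(j,k)$ for which \eqref{divisors} is small form well separated groups, and that multiplication by a smooth function hardly couples different groups.

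No such information is available for a general planar domain, or for a hyperbolic surface. On general closed manifolds there are results on the long time existence of small solutions \cite{BBGI}, but they do not yield periodic orbits. To our knowledge the following question has remained unanswered in every dimension larger than one.

\begin{OProb}
Do the linear modes of the wave equation on a general domain, or on a general compact manifold, continue to periodic solutions of the nonlinear equation?
\end{OProb}

We answer it in dimension two. Only two properties of $P$ will be used, so we state the result in those terms. Let $X$ be a finite measure space. Let $P$ be a self-adjoint operator with compact resolvent on the real space $L^2=L^2(X)$, with domain $D(P)$. Eigenvalues are counted with multiplicity. We assume that, for some constant $C_0$,
\begin{itemize}
\item[(P1)] $\#\{j:\lm_j\leq\Lambda\}\leq C_0\Lambda$ for all $\Lambda\geq1$;
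\item[(P2)] $\|\psi\|_{L^\infty}\leq C_0\big(\|P\psi\|_{L^2}+\|\psi\|_{L^2}\big)$ for all $\psi\in D(P)$;
\item[(F)] $f(x,u)=\sum_{n\geq3}a_n(x)u^n$ near $u=0$, with real coefficients and $\|a_n\|_{L^\infty}\leq C_0^n$.
\end{itemize}
Let $\lm_*>0$ be a simple eigenvalue of $P$ with eigenfunction $\va$, $\|\va\|_{L^2}=1$. Suppose that
\begin{equation}\label{kappa}
\kappa:=\frac34\int_Xa_3\va^4\,dx\neq0,
\end{equation}
and set
\begin{equation}\label{Theta}
\Theta:=\frac{3\|a_3\va^2\|_{L^\infty}}{|\kappa|},\qquad
K:=\max\big\{3,\lfloor\sqrt\Theta\rfloor\big\}.
\end{equation}
Our main result is the following.

\begin{Thm}\label{main thm}
Assume {\rm (P1)}, {\rm (P2)} and {\rm (F)}. Let $\lm_*>0$ be a simple eigenvalue which satisfies \eqref{kappa} and
\begin{equation}\label{nonres}
k^2\lm_*\notin\Spec(P)\qquad\text{for }k=0\text{ and for }k=2,\dots,K .
\end{equation}
Then there are a constant $C$ and a Borel set $\mathscr C\subset(0,\infty)$ with
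\begin{equation}\label{density}
\big|(0,\tau)\setminus\mathscr C\big|\leq C\tau|\log\tau|^{-1/32}\qquad\text{for all small }\tau>0,
\end{equation}
such that the following holds. For $\mu\in\mathscr C$ and $\omega=(\lm_*+\mu\sgn\kappa)^{1/2}$, equation \eqref{wave} has a real analytic solution $u:\R\to D(P)$ of minimal period $2\pi/\omega$, and
\begin{equation}\label{asymptotics}
\sup_{t\in\R}\Big\|u(t)-\sqrt{\mu/|\kappa|}\;\va\cos\omega t\Big\|_{L^\infty}\leq C\mu^{2/3}.
\end{equation}
\end{Thm}

Since (P1) and (P2) place no restriction on the geometry of a surface, we obtain

\begin{Cor}\label{main cor}
Let $P_0$ be one of the following operators:
\begin{itemize}
\item[$(a)$] $-\Delta$ with Dirichlet conditions on a bounded open subset of $\R^2$;
\item[$(b)$] $-\Delta_g$ on a smooth compact Riemannian surface, with Dirichlet or Neumann conditions if there is a boundary;
\item[$(c)$] $-\Delta$ with Dirichlet conditions on a bounded axisymmetric open subset of $\R^3$, acting on axisymmetric functions;
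\item[$(d)$] $\Delta_g^2$ on a closed Riemannian manifold of dimension at most four.
\end{itemize}
Let $\nu$ be a simple eigenvalue of $P_0$, for instance the lowest one if the underlying space is connected. There is a closed discrete set $Z\subset\R$ such that, for every $m>-\nu$ with $m\notin Z$, the conclusion of Theorem \ref{main thm} holds with $\lm_*=\nu+m$ for both equations
\[
u_{tt}+P_0u+mu\pm u^3=0 .
\]
\end{Cor}

\begin{Rem}
Some comments on the hypotheses are in order.
\begin{itemize}
\item Condition \eqref{nonres} is a finite part of Lyapunov's condition. It is not an arithmetic condition. For $k>K$ the numbers $k^2\lm_*$ may be arbitrarily close to the spectrum, and may belong to it.
\item For the massless membrane equation $u_{tt}-\Delta u\pm u^3=0$ on a bounded planar domain, it suffices that none of $4\lm_1,9\lm_1,\dots,K^2\lm_1$ is a Dirichlet eigenvalue. If the eigenvalues are linearly independent over $\mathbb Q$, then the theorem applies to every linear mode. This is the case for generic domains \cite{PS}.
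\item The theorem does not cover multiple eigenvalues, or exact resonances of low order such as those of a rectangle with $m=0$. Nor does it cover the wave equation on a general domain of dimension at least three, where (P1) fails. We leave these cases open.
\end{itemize}
\end{Rem}

Periodic solutions of \eqref{wave} are critical points of the action
\begin{equation}\label{action}
\int_0^{2\pi/\omega}\!\!\int_X\Big(\frac12\,uPu-\frac12u_t^2+\int_0^uf(x,r)\,dr\Big)dx\,dt,
\end{equation}
which is strongly indefinite. Our argument has some resemblance to the work of Sire and Xu \cite{SX} on the strongly indefinite functional of the Dirac operator. They regard an explicit test function as an almost critical point. A reduction moves it onto a Nehari-type constraint, at a cost which is quadratic in the size of its gradient. The directions on which the linear operator degenerates are controlled by the nonlinear term. In the same way, we normalize a linear mode by the Nehari relation, let the cubic term control the kernel, and correct the test function with a quadratic error.

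The reduction in \cite{SX} rests on a spectral gap and on convexity. Neither is available for \eqref{action}, so no result of \cite{SX} is quoted here. We carry out a reduction on the first $N$ time harmonics, measure the quadratic error on the gradient rather than on the energy, and repeat the step with growing $N$. The resulting iteration is a Newton scheme of the type introduced in \cite{CW,Bou95}.

The main difficulty is to invert the Hessian with exponential decay in the time frequency $k$, knowing nothing about the eigenfunctions. Our new ingredient is Lemma \ref{key lemma}. Suppose that two eigenvalues resonate at the same time with the harmonics $k$ and $k+l$. Then $\lm_{j'}/\lm_j\approx(1+l/k)^2$, and so the pair $(j,j')$ almost determines $k$, whatever $\omega$ is. On the other hand, by Bessel's inequality a bounded function couples a given eigenfunction strongly to only a few others. Together these facts show that, for most $\omega$, all but a sublinear number of harmonics are weakly coupled to the rest. This takes the place of the separation property used in earlier work.

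The other tools are known. Parameters are excluded by eigenvalue variation, as in \cite{Bou95,BB10}. The principle that an $L^2$ bound and a sublinear number of bad sites imply exponential decay comes from Anderson localization \cite{BGS,Bou05}. We prove the version that we need by the conjugation method of Combes and Thomas \cite{CT}.

\medskip

The paper is arranged as follows. Section \ref{sec:analytic} contains the functional setting, the reduction estimate and the correction of almost critical points. Section \ref{sec:spectral} contains the spectral estimates. In Section \ref{sec:proof} we prove the main results in three steps:
\begin{itemize}
\item[1.] the construction of the test function and the inversion of the Hessian near it;
\item[2.] the iteration, which proves Theorem \ref{main thm};
\item[3.] the verification of the hypotheses for the operators of Corollary \ref{main cor}.
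\end{itemize}

\section{Analytical preliminaries}\label{sec:analytic}

From now on the hypotheses of Theorem \ref{main thm} are in force. The constants $c,C>0$, and the meaning of ``small'' and ``large'', depend only on $X$, $P$, $f$ and $\lm_*$. In particular they do not depend on the quantities $\vr$, $\sa$, $N$ and $V$ introduced below.

\subsection{Functional settings}

Let $I=[1,2]$ if $\kappa>0$, and $I=[-2,-1]$ if $\kappa<0$. For small $\vr>0$ and $s\in I$ we put
\[
E=\omega^2=\lm_*+\vr s\in[\lm_*/2,2\lm_*],\qquad u(t)=\sqrt\vr\,v(\theta),\qquad\theta=\omega t .
\]
We look for $v$ even and $2\pi$-periodic in $\theta$. Equation \eqref{wave} becomes
\begin{equation}\label{scaled}
\cf(v):=Av+g(v)=0,
\end{equation}
where
\[
A=A(s)=\vr^{-1}\big(P+\lm_*\pa_\theta^2\big)+s\pa_\theta^2,\qquad
g(v)=\sum_{n\geq3}\vr^{(n-3)/2}a_nv^n .
\]
Up to a positive factor, $\cf$ is the $L^2$-gradient of the action. We keep $\vr$ fixed and treat $s$ as a parameter.

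On the ray of functions $r\va\cos\theta$, $r>0$, the rescaled action is $-\frac s4r^2+\frac\kappa8r^4+O(\sqrt\vr)$. To leading order the Nehari relation therefore selects
\begin{equation}\label{vstar}
v_*=\sqrt{s/\kappa}\;\va\cos\theta .
\end{equation}
We note that
\begin{equation}\label{U}
3a_3v_*^2=sU,\qquad\text{where}\quad U=\frac3\kappa a_3\va^2\cos^2\theta,\quad\|U\|_{L^\infty}=\Theta .
\end{equation}

For a nonempty closed set $J\subset I$ and a Banach space $Y$, the norm of $\Lip(J;Y)$ is the sum of the supremum norm and the Lipschitz constant. By a \emph{family} on $J$ we mean a series
\[
v=\sum_{k\in\Z}v_k(s)e^{ik\theta},\qquad v_{-k}=v_k,\qquad s\in J,
\]
whose coefficients are real functions on $X$. For $\frac12\leq\sa\leq1$ we set
\[
\|v\|_{\sa,J}=\sum_{k\in\Z}e^{\sa|k|}\|v_k\|_{\Lip(J;L^\infty)} .
\]
This norm is submultiplicative. A family on $J$ extends to $I$ with the same norm: interpolate affinely across the gaps of $J$, and extend by constants beyond its extreme points.

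Let $v$ and $h$ lie in a fixed ball for $\|\cdot\|_{\sa,J}$, and let $\vr$ be small. By (F) and submultiplicativity,
\begin{gather}
\|g(v)-a_3v^3\|_{\sa,J}+\|g'(v)-3a_3v^2\|_{\sa,J}\leq C\sqrt\vr,\label{g1}\\
\|g(v+h)-g(v)-g'(v)h\|_{\sa,J}\leq C\|h\|_{\sa,J}^2 .\label{g2}
\end{gather}

Let $\ch$ be the Hilbert space of even, $2\pi$-periodic, square integrable functions of $\theta$ with values in $L^2$, with the measure $d\theta/2\pi$. The orthonormal system $1,\sqrt2\cos\theta,\sqrt2\cos2\theta,\dots$ identifies $\ch$ with $\bigoplus_{k\geq0}L^2$. We write $\Pi_N$ for the projection onto the harmonics $0\leq k\leq N$, and $\ch_N=\Pi_N\ch$. The operator $A$ is block diagonal, with blocks
\[
A_k=\vr^{-1}(P-Ek^2)=\vr^{-1}(P-\lm_*k^2)-sk^2 .
\]
Multiplication by a family $V$ has the blocks $V_{k-k'}+V_{k+k'}$ for $k,k'\geq1$. Its blocks at $(k,0)$ and $(0,k)$ are $\sqrt2V_k$ for $k\geq1$, and its block at $(0,0)$ is $V_0$.

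For a matrix $T=(T_{kk'})$ of bounded operators on $L^2$ we define
\[
|T|_\sa=\sup_{k'}\sum_ke^{\sa|k-k'|}\|T_{kk'}\| .
\]
This norm is also submultiplicative, and $|V(s)|_\sa\leq2\|V\|_{\sa,I}$. An unmarked norm $\|\cdot\|$ is always a Hilbert space operator norm. Given a family $V$, we consider the self-adjoint operator
\[
\cl_N=\cl_N(s)=\Pi_N(A+V)\Pi_N\qquad\text{on }\ch_N .
\]
For $V=g'(v)$ this is the truncated Hessian of the action at $v$.

\subsection{Reduction and the correction of almost critical points}

We shall use the following form of the Lyapunov--Schmidt reduction. Let a self-adjoint operator $\cl$ be written in $2\times2$ block form, with bounded off-diagonal blocks and with $\cl_{11}$ invertible. Then $\cl$ is invertible if and only if the reduced operator $\Sigma=\cl_{22}-\cl_{21}\cl_{11}^{-1}\cl_{12}$ is, and in that case
\begin{equation}\label{schur}
\cl^{-1}=\begin{pmatrix}\cl_{11}^{-1}&0\\0&0\end{pmatrix}
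+\begin{pmatrix}-\cl_{11}^{-1}\cl_{12}\\1\end{pmatrix}\Sigma^{-1}
\begin{pmatrix}-\cl_{21}\cl_{11}^{-1}&1\end{pmatrix}.
\end{equation}

\begin{Lem}\label{reduction lemma}
Let $N\geq17$. Let $\cl=A+T$ on $\ch_N$, where $T$ is symmetric and $|T|_\sa\leq N$. Suppose that $\{0,\dots,N\}$ is the disjoint union of two sets $G$ and $B$, that $\cl$ and its block $\cl_{GG}$ are invertible, and that
\[
\|\cl^{-1}\|\leq N^5,\qquad|\cl_{GG}^{-1}|_\sa\leq N .
\]
Then $|\cl^{-1}|_\sa\leq N^{10b+11}$, where $b=\#B$.
\end{Lem}

\begin{proof}
We may assume $b\geq1$. The reduced operator on $B$ is $\Sigma=A_{BB}+T'$, where
\[
T'=T_{BB}-T_{BG}\cl_{GG}^{-1}T_{GB}
\]
is symmetric and $|T'|_\sa\leq2N^3$. By \eqref{schur}, $\Sigma^{-1}$ is a block of $\cl^{-1}$. Hence $\|\Sigma^{-1}\|\leq N^5$.

Let $k_1<\dots<k_b$ be the elements of $B$. Define $\zeta:B\to\R$ by $\zeta(k_1)=0$ and
\[
\zeta(k_{i+1})-\zeta(k_i)=\max\big\{0,\ \sa(k_{i+1}-k_i)-10\log N\big\}.
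\]
For $k,k'\in B$, either $\zeta(k)=\zeta(k')$ or $|\zeta(k)-\zeta(k')|\leq\sa|k-k'|-10\log N$. In both cases
\[
\big|e^{\pm(\zeta(k)-\zeta(k'))}-1\big|\leq N^{-10}e^{\sa|k-k'|}.
\]
The diagonal operator $e^\zeta$ commutes with $A_{BB}$. Since $T'$ is symmetric, $|T'|_\sa$ controls both its row sums and its column sums. Schur's test gives
\[
\|e^{\pm\zeta}\Sigma e^{\mp\zeta}-\Sigma\|\leq2N^{-7},
\]
and a Neumann series gives $\|e^{\pm\zeta}\Sigma^{-1}e^{\mp\zeta}\|\leq2N^5$. We also have $|\zeta(k)-\zeta(k')|\geq\sa|k-k'|-10b\log N$. Therefore
\[
\|(\Sigma^{-1})_{kk'}\|\leq2N^5e^{-|\zeta(k)-\zeta(k')|}\leq2N^{10b+5}e^{-\sa|k-k'|},
\]
and so $|\Sigma^{-1}|_\sa\leq4N^{10b+6}$. By \eqref{schur},
\[
|\cl^{-1}|_\sa\leq N+4(1+N^2)^2N^{10b+6}\leq N^{10b+11}.\qedhere
\]
\end{proof}

We say that a family has \emph{degree at most $N$} if $v_k=0$ for $|k|>N$ and all $v_k(s)$ belong to $D(P)$. The next proposition corrects an almost critical point, with an error which is quadratic in its gradient.

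\begin{Prop}\label{correction}
Let $\vr$ be small, and let $v$ be a family on $I$ of degree at most $N$ with $\|v-v_*\|_{\sa,I}\leq1$. Put $V=g'(v)$. Let $J\subset I$ be closed and nonempty, let $M\geq N\geq1$, and suppose that
\[
|\cl_N(s)^{-1}|_\sa\leq M\quad\text{for }s\in J,\qquad\|\cf(v)\|_{\sa,J}\leq r .
\]
Then there is a family $h$ on $I$, of degree at most $N$, with $\|h\|_{\sa,I}\leq CM^7r$. If this bound is at most $1$, then
\begin{equation}\label{quadratic}
\|\cf(v+h)\|_{\sa',J}\leq CM^{14}r^2+Ce^{-(\sa-\sa')N}\qquad\text{for }\tfrac12\leq\sa'\leq\sa .
\end{equation}
\end{Prop}

\begin{proof}
For $s\in J$ set $h=-\cl_N^{-1}\Pi_N\cf(v)$. We have $\|V\|_{\sa,I}\leq C$, and thus
\[
|\cl_N(s)-\cl_N(s')|_\sa\leq CN^2|s-s'| .
\]
By the resolvent identity, the block $(\cl_N^{-1})_{kk'}$ has Lipschitz norm at most $CM^4e^{-\sa|k-k'|}$ on $J$. There are $N+1$ harmonics, so
\[
\sum_ke^{\sa|k|}\|h_k\|_{\Lip(J;L^2)}\leq CM^5r .
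\]
The equation for $h$ reads
\[
Ph_k=Ek^2h_k-\vr\big(Vh+\cf(v)\big)_k,\qquad|k|\leq N .
\]
It follows that $\sum_ke^{\sa|k|}\|Ph_k\|_{\Lip(J;L^2)}\leq CM^7r$. Now (P2) gives $\|h\|_{\sa,J}\leq CM^7r$. We extend $h$ to $I$ by interpolation, which keeps its coefficients in $D(P)$.

For $s\in J$ we have
\[
\cf(v+h)=\Pi_N\big(g(v+h)-g(v)-g'(v)h\big)+(1-\Pi_N)g(v+h).
\]
The first term is estimated by \eqref{g2}. The second has $\sa'$-norm at most $e^{-(\sa-\sa')N}\|g(v+h)\|_{\sa,J}$. This proves \eqref{quadratic}.
\end{proof}

\section{Spectral preliminaries}\label{sec: spectral}\label{sec:spectral}

In this section $V$ is any family on $I$ with
\begin{equation}\label{V bound}
\|V\|_{\sa,I}\leq R:=1+\|sU\|_{1,I}.
\end{equation}
Our aim is to find, for most $s$, a large set $G$ of harmonics to which Lemma \ref{reduction lemma} applies. The only property of $P$ used here is (P1). We fix an orthonormal basis $(e_j)$ of $L^2$ with $Pe_j=\lm_je_j$.

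\subsection{Variation of eigenvalues}

If an operator is not invertible, we give the norm of its inverse the value $+\infty$.

\begin{Lem}\label{variation}
Let $Q_0$ be self-adjoint and bounded below, with compact resolvent. Let $Q(s)=Q_0+Q_1(s)$, $s\in I$, where $Q_1(s)$ is bounded, symmetric and norm continuous in $s$. Suppose that each $Q(s)$ has at most $n$ eigenvalues in $(-\infty,1]$, and that for some $\gamma>0$
\[
Q_1(s)-Q_1(s')\leq-\gamma(s-s')\qquad\text{whenever }s>s' .
\]
Then $\big|\{s\in I:\|Q(s)^{-1}\|>\eta^{-1}\}\big|\leq2n\eta/\gamma$ for $0<\eta\leq1$.
\end{Lem}

\begin{proof}
Let $q_1(s)\leq q_2(s)\leq\cdots$ be the eigenvalues of $Q(s)$. The min-max principle gives $q_i(s)-q_i(s')\leq-\gamma(s-s')$ for $s>s'$. Hence $|q_i|<\eta$ on a set of measure at most $2\eta/\gamma$. This set is empty for $i>n$.
\end{proof}

We first apply this to a single harmonic. Put
\[
D_k=A_k+V_0 .
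\]
For $k\geq1$, the number of eigenvalues of $D_k$ in $(-\infty,1]$ is at most
\begin{equation}\label{count}
\#\{j:\lm_j\leq Ek^2+\vr(R+1)\}\leq Ck^2
\end{equation}
by (P1). If $k^2\geq2R$, then Lemma \ref{variation} applies with $\gamma=k^2/2$. We obtain
\begin{equation}\label{one harmonic}
\big|\{s\in I:\|D_k^{-1}\|>\rho\}\big|\leq C/\rho\qquad\text{for }\rho\geq1,\quad k^2\geq2R .
\end{equation}

\subsection{Coupling between different harmonics}

Let $N$ be a large integer, and set
\[
\rho=N^{1/16},\qquad W=\rho^3 .
\]
Let $S_k=S_k(s)$ be the spectral projection of $A_k$ for the interval $[-W,W]$. Its range is spanned by those $e_j$ for which
\begin{equation}\label{resonant}
|\lm_j-Ek^2|\leq\vr W .
\end{equation}
When \eqref{resonant} holds, we say that $(j,k)$ is \emph{resonant at $s$}.

The next lemma is the central estimate of the paper. The sum in it has about $N$ terms, while the bound is only of order $N^{3/8}\log N$.

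\begin{Lem}\label{key lemma}
For every integer $l\geq1$,
\[
\sum_{\sqrt N<k\leq N}\int_I\|S_{k+l}V_lS_k\|^2\,ds\leq CW^2\log N\;\|V_l\|_{\Lip(I;L^\infty)}^2 .
\]
\end{Lem}

\begin{proof}
Put $c_{jj'}(s)=\inp{V_l(s)e_j}{e_{j'}}$ and $m_{jj'}=\sup_{s\in I}|c_{jj'}(s)|$. Since $I$ has length one,
\[
m_{jj'}^2\leq2\int_I\big(|c_{jj'}|^2+|\pa_sc_{jj'}|^2\big)ds .
\]
Fix $j$, and let $j'$ run over a finite set. By Bessel's inequality, the vector $(c_{jj'})_{j'}$ has Lipschitz norm at most $\|V_l\|_{\Lip(I;L^\infty)}$ as a function with values in Euclidean space. Summing over $j'$ and enlarging the finite set, we get
\begin{equation}\label{bessel}
\sum_{j'\geq1}m_{jj'}^2\leq2\|V_l\|_{\Lip(I;L^\infty)}^2\qquad\text{for every }j .
\end{equation}

Let $L\geq\sqrt N$, and consider the integers $k\in(L,2L]$. Denote by $I_{jj'k}$ the set of $s\in I$ at which both $(j,k)$ and $(j',k+l)$ are resonant. Since $E=\lm_*+\vr s$, the first condition alone gives
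\begin{equation}\label{length}
|I_{jj'k}|\leq2W/L^2 .
\end{equation}

Suppose that $I_{jj'k}$ is not empty. For some value of $E$ we then have
\[
\lm_j=Ek^2\big(1+O(W/L^2)\big),\qquad\lm_{j'}=E(k+l)^2\big(1+O(W/L^2)\big),
\]
and $W/L^2\leq N^{-13/16}$ is small. By (P1), the first relation forces $j\leq CL^2$. Taking the quotient eliminates $E$:
\begin{equation}\label{ratio}
\Big|\log\Big(1+\frac lk\Big)-\frac12\log\frac{\lm_{j'}}{\lm_j}\Big|\leq\frac{CW}{L^2}.
\end{equation}
On $(L,2L]$ the function $k\mapsto\log(1+l/k)$ is decreasing, and its derivative has absolute value
\[
\frac l{k(k+l)}\geq\frac1{k(k+1)}\geq\frac1{6L^2}.
\]
Hence, for given $j$ and $j'$, at most $CW$ integers $k\in(L,2L]$ satisfy \eqref{ratio}. Together with \eqref{length} this yields
\[
\sum_{L<k\leq2L}|I_{jj'k}|\leq CW^2/L^2 .
\]

We bound the operator norm by the Hilbert--Schmidt norm and use \eqref{bessel}:
\[
\sum_{L<k\leq2L}\int_I\|S_{k+l}V_lS_k\|^2ds
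\leq\sum_{j\leq CL^2}\ \sum_{j'\geq1}m_{jj'}^2\sum_{L<k\leq2L}|I_{jj'k}|
\leq CW^2\|V_l\|_{\Lip(I;L^\infty)}^2 .
\]
The range $(\sqrt N,N]$ is covered by $C\log N$ intervals of this form, and the lemma follows.
\end{proof}

\subsection{Regular harmonics}

For $\sqrt N<k\leq N$ we define
\[
\Gamma_k(s)=\sum_{\substack{\sqrt N<k'\leq N\\k'\neq k}}e^{\sa|k'-k|}\|S_{k'}V_{k'-k}S_k\| .
\]
We call $k$ \emph{regular at $s$} if
\begin{equation}\label{regular}
\sqrt N<k\leq N,\qquad\|D_k^{-1}\|\leq\rho,\qquad\Gamma_k\leq\rho^{-3}.
\end{equation}
Let $G(s)$ be the set of regular harmonics, and let $B(s)=\{0,\dots,N\}\setminus G(s)$.

\begin{Lem}\label{few singular}
For large $N$ we have $\#B(s)\leq N^{31/32}$ for all $s\in I$ outside a set of measure at most $CN^{-1/32}$.
\end{Lem}

\begin{proof}
The operators $S_{k'}V_{k'-k}S_k$ and $S_kV_{k-k'}S_{k'}$ are adjoint to each other. So Lemma \ref{key lemma}, the Cauchy--Schwarz inequality and \eqref{V bound} give
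\[
\sum_k\int_I\Gamma_k\,ds\leq2\sum_{l\geq1}e^{\sa l}\sum_{\sqrt N<k\leq N}\int_I\|S_{k+l}V_lS_k\|\,ds\leq CW\sqrt{N\log N}.
\]
We count separately the harmonics which violate each condition in \eqref{regular}. By \eqref{one harmonic} and Chebyshev's inequality,
\[
\int_I\#B(s)\,ds\leq\sqrt N+1+\frac{CN}\rho+C\rho^3W\sqrt{N\log N}\leq CN^{15/16},
\]
because $\rho^3W=N^{3/8}$. A second use of Chebyshev's inequality completes the proof.
\end{proof}

\begin{Lem}\label{regular block}
Let $N$ be large, $s\in I$ and $G=G(s)$. Then the block $(\cl_N)_{GG}$ is invertible, and $|(\cl_N)_{GG}^{-1}|_\sa\leq N$.
\end{Lem}

\begin{proof}
Write $(\cl_N)_{GG}=D+T$, where $D$ is block diagonal with blocks $D_k$, and
\[
T_{k'k}=(1-\delta_{k'k})V_{k'-k}+V_{k'+k}.
\]
Then $|D^{-1}|_\sa\leq\rho$ and $|T|_\sa\leq2R$.

For $k\in G$ we have $A_kD_k^{-1}=1-V_0D_k^{-1}$. Since $|A_k|\geq W$ on the range of $1-S_k$, it follows that
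\[
\|D_k^{-1}(1-S_k)\|=\|(1-S_k)D_k^{-1}\|\leq\frac{1+R\rho}W\leq C\rho^{-2}.
\]
Let $k,k'\in G$ be distinct, and put $l=k'-k$. We insert the identity
\[
V_l=S_{k'}V_lS_k+(1-S_{k'})V_lS_k+V_l(1-S_k)
\]
between $D_{k'}^{-1}$ and $D_k^{-1}$, and obtain
\[
\|D_{k'}^{-1}V_lD_k^{-1}\|\leq\rho^2\|S_{k'}V_lS_k\|+C\rho^{-1}\|V_l\|_{L^\infty}.
\]
For the terms $V_{k'+k}$ we use $e^{\sa|k'-k|}\leq e^{-\sqrt N}e^{\sa(k'+k)}$, which holds because $k,k'>\sqrt N$ and $\sa\geq\frac12$. Summing over $k'$, we find
\[
|D^{-1}TD^{-1}|_\sa\leq\rho^2\max_{k\in G}\Gamma_k+C\rho^{-1}+R\rho^2e^{-\sqrt N}\leq C\rho^{-1}.
\]
Thus $|(D^{-1}T)^2|_\sa\leq\frac12$ for large $N$. Therefore $D+T=D(1+D^{-1}T)$ is invertible, with
\[
(D+T)^{-1}=\big(1-(D^{-1}T)^2\big)^{-1}\big(D^{-1}-D^{-1}TD^{-1}\big).
\]
Its norm $|\cdot|_\sa$ is at most $2(\rho+1)\leq N$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

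\subsection{The test function and some estimates}

Let $\mathbf e=\sqrt2\,\va\cos\theta$, a unit vector in $\ch$, and let $\Pi_*$ be the orthogonal projection onto $\R\mathbf e$. Let $\ch'$ be the orthogonal complement of $\mathbf e$ in $\ch_K$. The operator $A$ preserves the splitting $\ch_K=\ch'\oplus\R\mathbf e$. Since the mean value of $\cos^4\theta$ is $\frac38$, we have
\begin{equation}\label{kernel}
A\mathbf e=-s\mathbf e,\qquad\inp{U\mathbf e}{\mathbf e}=3 .
\end{equation}
By \eqref{nonres} and the simplicity of $\lm_*$,
\begin{equation}\label{low invertible}
P+\lm_*\pa_\theta^2\quad\text{is invertible on }\ch' .
\end{equation}

\begin{Lem}\label{test function}
For small $\vr$ there is a family $v^0$ on $I$, of degree at most $3$, such that
\[
\|v^0-v_*\|_{1,I}\leq C\vr,\qquad\|\cf(v^0)\|_{1,I}\leq C\sqrt\vr .
\]
\end{Lem}

\begin{proof}
Put $y=-sv_*+a_3v_*^3=s\big(\tfrac13U-1\big)v_*$. This function contains only the harmonics $1$ and $3$. Since $v_*$ is a multiple of $\mathbf e$, it follows from \eqref{kernel} that $y$ is orthogonal to $\mathbf e$. This is the Nehari relation. As $K\geq3$, we have $y\in\ch'$.

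By \eqref{low invertible} there is a unique $w\in\ch'$ with $(P+\lm_*\pa_\theta^2)w=-y$. It equals $|s|^{3/2}$ times a function which is independent of $s$ and $\vr$. It has degree at most $3$, and (P2) gives $\|w\|_{1,I}\leq C$. For $v^0=v_*+\vr w$ we compute
\[
\cf(v^0)=-y-sv_*+\vr s\,\pa_\theta^2w+g(v^0)=g(v^0)-a_3v_*^3+\vr s\,\pa_\theta^2w .
\]
The claim now follows from \eqref{g1}.
\end{proof}

Next we bound the inverse of the Hessian in $L^2$. Here the cubic term makes the direction $\mathbf e$ nondegenerate.

\begin{Lem}\label{L2 bound}
There is $\delta\in(0,1]$ with the following property. Let $\vr\leq\delta$, let $\|V-sU\|_{\sa,I}\leq\delta$, and let $N$ be large. Then $\|\cl_N(s)^{-1}\|\leq N^5$ for all $s\in I$ outside a set of measure at most $C/N$.
\end{Lem}

\begin{proof}
In this proof $O(\delta)$ denotes an operator-valued function of $s$ whose Lipschitz norm on $I$ is at most $C\delta$. The Lipschitz norm is submultiplicative, so Neumann series can be summed in it.

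The operator $\pa_\theta^2$ is bounded on $\ch_K$. Hence \eqref{low invertible} gives
\[
A^{-1}=\vr\big(P+\lm_*\pa_\theta^2+\vr s\pa_\theta^2\big)^{-1}=O(\delta)\qquad\text{on }\ch'
\]
for small $\delta$. The block of $\cl_K$ on $\ch'$ therefore has an inverse which is $O(\delta)$. By \eqref{kernel}, the corresponding reduced operator on $\R\mathbf e$ is the number
\[
-s+3s+O(\delta)=2s+O(\delta).
\]
Formula \eqref{schur} now gives
\begin{equation}\label{low inverse}
\cl_K^{-1}=\frac1{2s}\Pi_*+O(\delta).
\end{equation}

We reduce a second time, eliminating $\ch_K$ from $\cl_N$. Let $\Pi'=\Pi_N-\Pi_K$. By \eqref{low inverse}, the reduced operator on $\Pi'\ch$ is
\[
Q(s)=A(s)+s\,\Pi'\Big(U-\frac12U\Pi_*U\Big)\Pi'+O(\delta).
\]
We have $U\leq\Theta$ and $U\Pi_*U\geq0$, and $\pa_\theta^2\leq-(K+1)^2$ on $\Pi'\ch$. So, for $s>s'$,
\[
Q(s)-Q(s')\leq-\big((K+1)^2-\Theta-C\delta\big)(s-s').
\]
By \eqref{Theta}, $(K+1)^2>\Theta$. We fix $\delta$ so small that the coefficient in parentheses is positive.

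The difference $Q-A$ is bounded by $C$. As in \eqref{count}, $Q(s)$ has at most $C\sum_{k\leq N}k^2\leq CN^3$ eigenvalues in $(-\infty,1]$. Lemma \ref{variation} with $\eta=N^{-4}$ shows that $\|Q(s)^{-1}\|\leq N^4$ outside a set of measure at most $C/N$. For such $s$, \eqref{schur} and \eqref{low inverse} give $\|\cl_N^{-1}\|\leq CN^4\leq N^5$.
\end{proof}

Combining the preceding estimates, we arrive at the bound required in Proposition \ref{correction}.

\begin{Prop}\label{inverse}
Let $\vr$ be small, let $\frac12\leq\sa\leq1$ and $\|V-sU\|_{\sa,I}\leq\delta$, and let $N$ be large. Then there is a closed set $J\subset I$ such that
\[
|I\setminus J|\leq CN^{-1/32}\qquad\text{and}\qquad
|\cl_N(s)^{-1}|_\sa\leq\exp\big(N^{63/64}\big)\quad\text{for all }s\in J .
\]
\end{Prop}

\begin{proof}
The family $V$ satisfies \eqref{V bound}. Remove from $I$ the exceptional sets of Lemmas \ref{few singular} and \ref{L2 bound}. By inner regularity of Lebesgue measure, the remaining set contains a closed set $J$ with $|I\setminus J|\leq CN^{-1/32}$. For $s\in J$, Lemma \ref{regular block} allows us to apply Lemma \ref{reduction lemma} with $G=G(s)$ and $B=B(s)$. We get
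\[
\log|\cl_N(s)^{-1}|_\sa\leq\big(10N^{31/32}+11\big)\log N\leq N^{63/64}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main thm}}

Put $\beta=127/128$ and define
\[
N_0=\Big\lfloor\big(\tfrac13|\log\vr|\big)^{1/\beta}\Big\rfloor,\qquad N_n=2^nN_0,\qquad
r_n=\exp\big(-N_n^\beta\big),\qquad M_n=\exp\big(N_n^{63/64}\big).
\]
Let $\sa_0=1$ and $\sa_{n+1}=\sa_n-3N_n^{\beta-1}$. Note that $N_0\to\infty$ as $\vr\to0$, and that
\[
\vr^{1/3}\leq r_0\leq e\,\vr^{1/3},\qquad r_{n+1}=r_n^{2^\beta}.
\]
For small $\vr$ we therefore have
\begin{equation}\label{sums}
\sa_n\geq\tfrac12\ \text{ for all }n,\qquad
\sum_{n\geq0}r_n^{1/2}\leq C\vr^{1/6},\qquad
\sum_{n\geq0}N_n^{-1/32}\leq C|\log\vr|^{-1/32}.
\end{equation}
Let $C_1$ be the largest of the constants in Proposition \ref{correction}, Lemma \ref{test function} and Proposition \ref{inverse}. Since $\beta>63/64$ and $2^\beta<2$, for small $\vr$ and all $n\geq0$ we also have $M_n\geq N_n$ and
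\begin{equation}\label{numerology}
C_1M_n^7r_n\leq r_n^{1/2},\qquad C_1M_n^{14}r_n^2+C_1r_n^3\leq r_{n+1}.
\end{equation}

We construct closed sets $I=J_0\supset J_1\supset\cdots$, and families $v^n$ on $I$ of degree at most $N_n$, such that
\begin{itemize}
\item[(i)] $\displaystyle\|v^n-v_*\|_{\sa_n,I}\leq C_1\vr+\sum_{i<n}r_i^{1/2}$;
\item[(ii)] $\|\cf(v^n)\|_{\sa_n,J_n}\leq r_n$;
\item[(iii)] $\displaystyle|I\setminus J_n|\leq C_1\sum_{i<n}N_i^{-1/32}$.
\end{itemize}
For $n=0$ we use Lemma \ref{test function}, noting that $C_1\sqrt\vr\leq r_0$.

Suppose that $v^n$ and $J_n$ have been found, and let $V=g'(v^n)$. By (i), \eqref{sums}, \eqref{g1} and \eqref{U},
\[
\|v^n-v_*\|_{\sa_n,I}+\|V-sU\|_{\sa_n,I}\leq C\vr^{1/6}\leq\delta,
\]
uniformly in $n$. Let $J$ be the set given by Proposition \ref{inverse} for $N=N_n$ and $\sa=\sa_n$, and put $J_{n+1}=J_n\cap J$. Then (iii) holds for $n+1$. In particular $J_{n+1}$ is not empty, by \eqref{sums}.

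We apply Proposition \ref{correction} on $J_{n+1}$, with $M=M_n$, $r=r_n$ and $\sa'=\sa_{n+1}$. Observe that $e^{-(\sa_n-\sa_{n+1})N_n}=r_n^3$. By \eqref{numerology}, we obtain a family $h^n$ with
\[
\|h^n\|_{\sa_n,I}\leq r_n^{1/2},\qquad\|\cf(v^n+h^n)\|_{\sa_{n+1},J_{n+1}}\leq r_{n+1}.
\]
Thus $v^{n+1}=v^n+h^n$ satisfies (i) and (ii), and the induction is complete.

The sequence $(v^n)$ converges in the norm $\|\cdot\|_{1/2,I}$ to a family $v$. Let $J^\vr=\bigcap_nJ_n$. By \eqref{sums},
\begin{equation}\label{limit}
\|v-v_*\|_{1/2,I}\leq C\vr^{1/6},\qquad|I\setminus J^\vr|\leq C|\log\vr|^{-1/32}.
\end{equation}
For $s\in J^\vr$ and $k\in\Z$ we have
\[
Pv^n_k=Ek^2v^n_k-\vr\,g(v^n)_k+\vr\,\cf(v^n)_k .
\]
The right-hand side converges in $L^\infty$, and its last term tends to zero. Since $P$ is closed, we conclude that $v_k\in D(P)$ and
\[
Pv_k=Ek^2v_k-\vr\,g(v)_k .
\]
Hence $v_k$ decays exponentially in the graph norm of $P$. So $v$ is a real analytic function of $\theta$ with values in $D(P)$, and it solves \eqref{scaled}.

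It follows that $u(t)=\sqrt\vr\,v(\omega t)$ solves \eqref{wave}. With $\mu=\vr|s|$, the first estimate in \eqref{limit} gives \eqref{asymptotics}. It also shows that $v_1\neq0$, so the minimal period of $u$ is $2\pi/\omega$.

Finally, we take $i_0$ large and set
\[
\mathscr C=\bigcup_{i\geq i_0}\big\{2^{-i}|s|:s\in J^{2^{-i}}\big\}.
\]
For small $\tau$, the second estimate in \eqref{limit} gives
\[
|(0,\tau)\setminus\mathscr C|\leq C\sum_{2^{-i}<\tau}2^{-i}\,i^{-1/32}\leq C\tau|\log\tau|^{-1/32}.
\]
This is \eqref{density}, and the theorem is proved.\qed

\subsection{Proof of Corollary \ref{main cor}}

We first check (P1) and (P2) for $P_0$.

In cases $(b)$ and $(d)$, (P1) follows from Weyl's law. Indeed, an operator of order $p$ in dimension $n$ has $O(\Lambda^{n/p})$ eigenvalues below $\Lambda$, and here $n\leq p$. Condition (P2) follows from elliptic regularity and the embedding $H^p\subset L^\infty$.

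In case $(a)$, enclose the open set in a square. Then (P1) follows from the monotonicity of Dirichlet eigenvalues with respect to the domain.

In case $(c)$, the space $X$ is the meridian section of the open set, with the measure $2\pi r\,dr\,dz$. Enclose the set in a coaxial cylinder of radius $R_0$ and height $H_0$. The axisymmetric Dirichlet eigenvalues of the cylinder are
\[
\frac{j_{0,a}^2}{R_0^2}+\frac{\pi^2b^2}{H_0^2},\qquad a,b\geq1,
\]
where $j_{0,a}\geq ca$ are the positive zeros of the Bessel function of order zero. The min-max principle on axisymmetric functions gives (P1).

In both cases $(a)$ and $(c)$, the Dirichlet heat kernel is bounded by the Euclidean one \cite{Davies}. Hence $\|e^{-tP_0}\|_{L^2\to L^\infty}\leq Ct^{-n/4}$, with $n=2$ or $n=3$. Since $n<4$, the operator
\[
(1+P_0)^{-1}=\int_0^\infty e^{-t}e^{-tP_0}\,dt
\]
is bounded from $L^2$ to $L^\infty$. This is (P2).

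Both properties pass to $P=P_0+m$, with a different constant $C_0$. For $f=\pm u^3$ we have $\kappa=\pm\frac34\int_X\va^4\,dx\neq0$. The eigenfunction $\va$ does not depend on $m$, and so neither does $K$. Let $\nu_j$ be the eigenvalues of $P_0$. Condition \eqref{nonres} fails for $\lm_*=\nu+m$ exactly when $m$ belongs to
\[
Z=\Big\{\frac{\nu_j-k^2\nu}{k^2-1}:\ j\geq1,\ k\in\{0,2,\dots,K\}\Big\}.
\]
Since $\nu_j\to\infty$, this set has finitely many points in each bounded interval. Theorem \ref{main thm} applies for every $m>-\nu$ outside $Z$.\qed

\end{document}
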